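\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\title{Oscillatory Motions and Their Absence on the Energy Levels of the Planar Circular Restricted Three Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Take the planar circular restricted three body problem with any mass ratio $0<\mu\le10^{-3}$, a range which contains the Sun-Jupiter pair. We show that every combination of past and future final motions occurs on every energy level outside a discrete set. We also show that this is false for general masses: on an open set of mass ratios and energies there are no oscillatory motions at all. The proofs are not computer assisted.
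\end{abstract}

\section{Introduction}

In the planar circular restricted three body problem (PCR3BP) a massless particle is attracted by two primaries, of masses $1-\mu$ and $\mu$, in uniform circular motion. We identify the plane with $\mathbb C$. In the frame rotating with the primaries the Hamiltonian is
\begin{equation}\label{eq:H}
H(q,p)=\frac{|p|^2}{2}-q_1p_2+q_2p_1-\frac{1-\mu}{|q+\mu|}-\frac{\mu}{|q-1+\mu|},
\end{equation}
and $|p|$ is the speed in the inertial frame. By the classification of Chazy \cite{Ch}, an orbit which exists as $t\to\pm\infty$ belongs to one of four classes:
\begin{itemize}
\item $H^\pm$ (hyperbolic): $|q|\to\infty$ and $|p|$ has a positive limit.
\item $P^\pm$ (parabolic): $|q|\to\infty$ and $|p|\to0$.
\item $B^\pm$ (bounded): $\limsup|q|<\infty$.
\item $OS^\pm$ (oscillatory): $\limsup|q|=\infty$ and $\liminf|q|<\infty$.
\end{itemize}

Capi\'nski, Guardia, Mart\'in, Seara and Zgliczy\'nski \cite{CGMSZ} gave a computer assisted proof that all sixteen combinations of past and future occur for the Sun-Jupiter mass ratio $\mu=0.0009537$ on the level $H=-1$, and on levels sufficiently close to it. Our main result treats the whole energy axis and an explicit interval of masses.

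\begin{theorem}\label{th:main}
Let $0<\mu\le10^{-3}$. There is a set $\mathcal E\subset\mathbb R$, with finitely many points in each bounded interval and no points in $\{\frac1{10}\le|h|\le1\}$, such that for every $h\in\mathbb R\setminus\mathcal E$
\[
X^+\cap Y^-\cap\{H=h\}\ne\emptyset\qquad\text{for all }X,Y\in\{H,P,B,OS\}.
\]
Moreover, with $r_0=0.6h^2+0.02$, the level $\{H=h\}$ contains
\begin{itemize}
\item orbits with $\limsup_{t\to\pm\infty}|q|=\infty$ and $\liminf_{t\to\pm\infty}|q|\le r_0$;
\item periodic orbits with $\min|q|\le r_0$ and $\max|q|$ arbitrarily large.
\end{itemize}
None of these orbits has a collision.
\end{theorem}

It is natural to expect the same conclusion for all masses and all energies. Our second result disproves this, even if one allows a null set of exceptional parameters.

\begin{theorem}\label{th:gap}
For all $(\mu,h)$ in an open neighbourhood of $(\frac12,\frac34)$,
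\[
OS^+\cap\{H=h\}=OS^-\cap\{H=h\}=\emptyset .
\]
On these levels every orbit of $P^-$ which does not end in a collision belongs to $H^+$, and symmetrically in time. Thus at least ten of the sixteen combinations do not occur.
\end{theorem}

We do not know whether $\mathcal E$ is empty, and we do not estimate the neighbourhood in Theorem \ref{th:gap}. At the parameters of \cite{CGMSZ}, the bound $r_0=0.5002$ obtained there is sharper than ours.

Oscillatory motions were first constructed by Sitnikov \cite{Si}, and Moser \cite{Mo} derived them from symbolic dynamics. For the PCR3BP with $-H$ large they were obtained by Llibre and Sim\'o \cite{LS} for small $\mu$, and by Guardia, Mart\'in and Seara \cite{GMS} for every $\mu$. Gorodetski and Kaloshin \cite{GK} study their Hausdorff dimension in that regime. Guardia, Lamas and Seara construct all the combinations near collision with the Sun \cite{GLS1} and with Jupiter \cite{GLS2}, for sufficiently small $\mu$ and energies near $0$ and $-1$ respectively. Pasiut \cite{Pa} treats $\mu=1/82$ with computer assistance. For a different model, the restricted isosceles problem, Paradela and Terracini \cite{PT} give a non-perturbative variational construction. We know of no earlier result for the PCR3BP which covers all but a discrete set of energies, or which excludes oscillatory motions from an energy level when $0<\mu<1$.

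\subsection{The Moser scheme and the segment between the primaries}

Parabolic orbits form the stable and unstable manifolds of a periodic orbit at infinity \cite{McG}. Following Moser, we obtain all final motions from a crossing of these manifolds. As in \cite{CGMSZ}, a topological crossing is enough, and reversibility locates the intersections. This part is in Section \ref{sec:inf}.

The difficulty is to show that the manifolds do not coincide. We do this without computing their splitting. In Section \ref{sec:deg} we show that coincidence on infinitely many levels of a bounded interval spreads to the whole manifolds. We also show that coinciding manifolds cannot pass symmetrically between the primaries unless $h$ is near zero, because the passage reverses the sign of the action of a loop. Section \ref{sec:bounds} provides a symmetric homoclinic orbit on every level, and Section \ref{sec:main} proves Theorem \ref{th:main}.

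The same sign reversal is behind Theorem \ref{th:gap}. In Euler's problem of two equal fixed centres, a zero energy orbit which passes between the centres leaves with the opposite angular momentum. In the PCR3BP such a change turns a retrograde parabolic orbit into a hyperbolic one. In Section \ref{sec:gap} we prove with explicit barriers that, at $(\mu,h)=(\frac12,\frac34)$, every incoming parabolic orbit is expelled in this way.

\section{Preliminaries}

We write $a\wedge b=\operatorname{Im}(\bar ab)$ and
\[
m=1-\mu,\quad \rho=|q+\mu|,\quad d=|q-m|,\quad U=\frac m\rho+\frac\mu d,\quad G=q\wedge p,\quad E=\frac{|p|^2}2-U,
\]
so that $H=E-G$. In polar coordinates $q=re^{i\phi}$,
\[
\dot\phi=\frac G{r^2}-1,\qquad \dot E=\dot G=\partial_\phi U,\qquad \ddot r=\frac{G^2}{r^3}+\partial_rU,\qquad \frac{d^2}{dt^2}\frac{r^2}2=2E+2U+q\cdot\nabla U .
\]
The flow is reversed by $\mathcal S(q,p)=(\bar q,-\bar p)$.

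We use the Thiele--Burrau regularization \cite{Sz}. Put
\begin{equation}\label{eq:TB}
q=\tfrac12-\mu+\tfrac12\cosh(\xi+i\eta),\qquad \lambda:=p\cdot dq=p_\xi\,d\xi+p_\eta\,d\eta,
\end{equation}
with $\xi\in\mathbb R$ and $\eta\in\mathbb T=\mathbb R/2\pi\mathbb Z$. This cylinder covers the plane twice, with $(\xi,\eta)\sim(-\xi,-\eta)$, and $\xi=0$ lies over the segment between the primaries. The function $\rho d\,(H-h)$ is analytic in the new variables and in $(\mu,h)$. Its flow on the zero level is the flow on $\{H=h\}$, with time differential $dt/(\rho d)$, continued through collisions. Bounded sets of positions correspond to relatively compact subsets of this level, and collisions are crossed with nonzero speed. Hence, for orbits starting in a compact set, a bound on the physical time gives a bound on the regularized time. Orbits are regularized unless stated otherwise.

We will repeatedly use an elementary estimate. Suppose that a function $\varrho$ increases from $\varrho(0)=\varrho_0$ and that $\frac{d^2}{dt^2}(\varrho^2/2)\ge k/\varrho$. Then $(\varrho\dot\varrho)^2\ge2k(\varrho-\varrho_0)$, and integration gives
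\begin{equation}\label{eq:time}
t\le\frac{\sqrt2\,(\varrho+2\varrho_0)\sqrt{\varrho-\varrho_0}}{3\sqrt k}\le\frac{2\varrho^{3/2}}{3\sqrt k},\qquad\quad \int_0^t\varrho^{-3}dt\le\frac{\pi\,\varrho_0^{-3/2}}{2\sqrt{2k}}\quad(\varrho_0>0).
\end{equation}

\section{The parabolic manifolds at infinity}\label{sec:inf}

Fix a bounded open interval of energies $I\supset[-2,2]$. Let $R$ be large, depending only on $I$, and put $R_h=R-h^2/2$. Since the centre of mass is at the origin, $V=U-1/r$ is $O(r^{-3})$. On $\{H=h\}$ we consider the annuli
\[
\Sigma^\pm=\{r=R_h,\ \pm\dot r>0,\ E<1\},
\]
with coordinates $\phi$ and $w=|p|^2/2-1/r=E+V$.

Suppose that $r\ge R_h$ and $E\le1$ at some time. Then, in both time directions and for as long as $r\ge R_h$,
\begin{equation}\label{eq:concave}
|E|\le2,\qquad -2r^{-2}\le\ddot r\le-\tfrac12r^{-2}.
\end{equation}
Indeed, the first bound implies the second and $|\dot r|\le3$. Hence $\int r^{-2}dt\le12$, so $E$ varies by only $O(1/R)$ and the first bound persists.

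It follows that an orbit starting on $\Sigma^+$ either escapes monotonically, or has a single maximum of $r$ and returns transversally to $\Sigma^-$. The inequality $\ddot r\ge-2r^{-2}$ needs no assumption on $E$. Therefore an orbit is in $H^+$ if and only if at some time
\begin{equation}\label{eq:hyp}
r>R,\qquad \dot r>2/\sqrt r .
\end{equation}
In particular, returning and escaping hyperbolically are both open conditions.

\subsection{The local manifolds}

The next lemma is essentially due to McGehee \cite{McG}. We include a proof because we need analyticity in $h$.

\begin{lemma}\label{lem:local}
The points of $\Sigma^+$ which escape parabolically without returning form a graph $\gamma^s_h=\{w=\kappa(\phi,h)\}$. The function $\kappa$ is $O(R^{-3})$, real analytic in $(\phi,h)$, and continuous in $(\phi,h,\mu)$. Points above $\gamma_h^s$ escape hyperbolically, and points below it return to $\Sigma^-$.
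\end{lemma}

\begin{proof}
Use $\sigma=r+h^2/2\ge R$ as independent variable and put $\vartheta=\phi+\frac{\sqrt2}3\sigma^{3/2}$. With $G=w-V-h$ and $y=\dot r=(2w+2/r-G^2/r^2)^{1/2}$,
\[
\frac{dw}{d\sigma}=a:=\partial_rV+\frac{G\,\partial_\phi V}{r^2y},\qquad \frac{d\vartheta}{d\sigma}=b:=\frac{G/r^2-1}{y}+\sqrt{\frac\sigma2}.
\]
Keep $\sigma$ real. Let $w,\vartheta,h$ be complex, with $|w|\le1/(2\sigma)$, $|\operatorname{Im}\vartheta|\le1$ and $h$ near $\bar I$. Then $y^2=\frac2\sigma(1+\sigma w+O(\sigma^{-2}))$, so $a$ and $b$ are holomorphic, with
\[
a=O(\sigma^{-4}),\qquad b=O(\sigma^{-3/2}+\sigma^{3/2}|w|).
\]
For $|w|\le\sigma^{-11/4}$ and $|\operatorname{Im}\vartheta|\le\frac12$, Cauchy's estimates give
\[
a_\vartheta=O(\sigma^{-4}),\qquad a_w=O(\sigma^{-3}),\qquad b_\vartheta=O(\sigma^{-5/4}),\qquad b_w=O(\sigma^{3/2}).
\]
Hence, for $|\operatorname{Im}\vartheta_0|<\frac14$, the operator
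\[
(w,\vartheta)\mapsto\Big(-\int_\sigma^\infty a,\ \ \vartheta_0+\int_R^\sigma b\Big)
\]
preserves the set $\{|w|\le\sigma^{-11/4},\ |\vartheta-\vartheta_0|\le\frac14\}$. It is a contraction there, with constant $O(R^{-1/4})$ in the norm $\sup\sigma^{11/4}|w|+\sup|\vartheta|$. The fixed point is holomorphic in $(\vartheta_0,h)$, continuous in $\mu$, and has $w=O(\sigma^{-3})$. For real data it is a parabolic orbit, and its value $w(R)$ defines $\kappa$.

Conversely, a parabolic orbit has $y^2\ge1/r$ by \eqref{eq:concave}. So $a=O(\sigma^{-4})$, $w=O(\sigma^{-3})$ and $b=O(\sigma^{-3/2})$, and the orbit is the fixed point.

The complement of the graph has two components, and it is the disjoint union of the open sets of returning and of hyperbolic points. Points with $\dot r$ near $0$ return, and points with $E$ near $1$ are hyperbolic.
\end{proof}

Put $\gamma^u_h=\mathcal S\gamma^s_h\subset\Sigma^-$. Every orbit of $P^+$ meets $\gamma_h^s$, and every orbit of $P^-$ meets $\gamma^u_h$, exactly once. On both curves $|G+h|<\frac1{10}$, since $R$ is large. Let $v^+$ and $v^-$ denote the height, in the coordinate $w$, above $\gamma_h^s$ and $\gamma_h^u$. The return after an excursion defines a continuous map $O:\{v^+<0\}\to\{v^-<0\}$.

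\begin{lemma}\label{lem:exc}
For a sequence of excursions with initial points $z_n$ the following are equivalent: $v^+(z_n)\to0$; the maxima of $r$ tend to $\infty$; $v^-(O(z_n))\to0$. In this case the increments of $\phi$ tend to $-\infty$.
\end{lemma}

\begin{proof}
The first condition implies the second by continuity of the flow. Assume the second. At $z_n$ we have $E=O(1/R)$ and $\dot r^2\ge1/(2R)$ for large $n$, by \eqref{eq:concave}, so all limit points lie in $\Sigma^+$. They neither return nor escape hyperbolically, so they lie on $\gamma^s_h$. The equivalence with the third condition follows by reversibility. Finally, $\dot\phi\le-\frac12$ and the flight times tend to $\infty$.
\end{proof}

\subsection{From a crossing to all final motions}

A point $z\in\gamma^u_h$ is \emph{homoclinic} if its orbit reaches $\gamma^s_h$. We denote the point of arrival by $T(z)$ and the physical time of transit by $\tau(z)$. The map $T$ is injective. Near a homoclinic point it extends to an analytic Poincar\'e map from $\Sigma^-$ to $\Sigma^+$, depending analytically on $h$. The restriction $M(\phi,h)$ of $v^+\circ T$ to $\gamma_h^u$ is then a locally defined analytic function.

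\begin{definition}
A homoclinic point is a \emph{crossing} if it is an isolated zero at which $M(\cdot,h)$ changes sign. It is \emph{degenerate} if $M(\cdot,h)$ vanishes identically near it. It is \emph{totally degenerate} if $M$ vanishes identically near it as a function of both variables.
\end{definition}

The following is a topological version of Moser's construction \cite{Mo}; compare \cite{CGMSZ}. We phrase it in terms of the stretching of paths, as in \cite{PZ}.

\begin{proposition}\label{pr:cross}
Suppose that the level $h$ contains a crossing whose orbit has no collision and satisfies $\min|q|<r_0$. Then all the conclusions of Theorem \ref{th:main} hold on this level.
\end{proposition}

\begin{proof}
Take a small rectangle $N=[\phi_1,\phi_2]\times[-\epsilon,\epsilon]$ around the crossing, in the coordinates $(\phi,v^-)$, such that $f=v^+\circ T$ is $\le-c$ on one vertical side and $\ge c$ on the other, for some $c>0$. We may assume that the orbit segments from $N$ to $T(N)$ avoid collisions and enter $\{|q|<r_0\}$. Call a path in $N$ \emph{horizontal} if it joins the vertical sides.

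On $N\cap\{f<0\}$ put $\mathcal P=O\circ T$, and let $\Phi$ be a continuous real lift of its angle. By Lemma \ref{lem:exc}, $\Phi\to-\infty$ and $v^-\circ\mathcal P\to0$ uniformly as $f\to0^-$. Decrease $c$ so that $|v^-\circ\mathcal P|<\epsilon$ on $\{-c\le f<0\}$. The sets
\[
N_n=\{z\in N:\ f(z)<0,\ (\Phi(z)+2\pi n,\,v^-(\mathcal Pz))\in N\}
\]
are compact. The maximum of $r$ during the excursion is bounded on each $N_n$, and tends to $\infty$ uniformly with $n$.

Choose $n_0$ with $\Phi+2\pi n_0>\phi_2$ on $\{f=-c\}$. A horizontal path has a subpath which starts in $\{f=-c\}$ and stays in $\{-c\le f<0\}$ until it ends in $\{f=0\}$. So for each $n\ge n_0$ it has a subpath in $N_n$ whose image under $\mathcal P$ is horizontal.

By induction, given $n_1,\dots,n_k\ge n_0$, every horizontal path contains a point whose iterates visit $N_{n_1},\dots,N_{n_k}$ and then arrive, as we choose, in $\{f=0\}$ or in $\{f\ge c\}$. These two endings give $P^+$ and $H^+$. Starting on the path $v^-=0$ gives $P^-$, and starting on $v^-=\epsilon$ gives $H^-$. By compactness the itinerary can also be infinite in either or both directions. A constant tail gives $B^\pm$, and a tail tending to $\infty$ gives $OS^\pm$. This yields the sixteen combinations and the first item of the theorem.

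For $n\ge n_0$, the compact set $\{z\in N_n:\Phi(z)+2\pi n=\phi(z)\}$ meets every horizontal path. It therefore contains a continuum joining the bottom of $N$ to the top. The function $v^-\circ\mathcal P-v^-$ is $\ge0$ on the bottom and $\le0$ on the top, so it vanishes on this continuum. Thus $\mathcal P$ has a fixed point in $N_n$, which gives the periodic orbits.
\end{proof}

\section{Degenerate homoclinic orbits}\label{sec:deg}

In this section $\mu\in(0,1)$ is arbitrary.

\begin{lemma}\label{lem:limit}
Let $z_n\in\gamma^u_{h_n}$ be degenerate, with $z_n\to z$, $h_n\to h\in I$ and $\tau(z_n)$ bounded. Then $z$ is degenerate. If the $h_n$ are distinct, or if the $z_n$ are totally degenerate, then $z$ is totally degenerate.
\end{lemma}

\begin{proof}
The regularized transit times are bounded, so $z$ is homoclinic. For large $n$, the function $M$ near $z_n$ is the restriction of the function $M$ defined on a fixed rectangle around $(z,h)$. All three claims follow from the identity theorem.
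\end{proof}

\begin{lemma}\label{lem:spread}
If one point of $\gamma^u_h$ is totally degenerate, then all of them are.
\end{lemma}

\begin{proof}
On the surfaces $\bigcup_h\gamma^u_h$ and $\bigcup_h\gamma^s_h$, the form $d\lambda$ equals $a^u\,d\phi\wedge dh$ and $a^s\,d\phi\wedge dh$ respectively, with coefficients which are bounded for each $h$. Near a totally degenerate point, $T$ maps the first surface into the second, by $(\phi,h)\mapsto(\phi^+(\phi,h),h)$. The Poincar\'e--Cartan form $d\lambda-dh\wedge dt$ is an integral invariant, also for the regularized flow. This gives
\[
|\partial_\phi\tau|=|a^s(\phi^+,h)\,\partial_\phi\phi^+-a^u(\phi,h)|.
\]
On an arc of totally degenerate points of $\gamma^u_h$ the map $\phi\mapsto\phi^+$ is injective, so its total variation is at most $2\pi$. Hence $\tau$ is bounded on the arc. By Lemma \ref{lem:limit}, its endpoints are totally degenerate too. So a maximal open arc is the whole circle.
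\end{proof}

\begin{lemma}\label{lem:parity}
Suppose that all points of $\gamma^u_h$ are degenerate. Suppose also that one of their orbits contains a fixed point of $\mathcal S$ lying over the open segment between the primaries. Then $|h|<\frac1{10}$.
\end{lemma}

\begin{proof}
Here $T$ is a homeomorphism of $\gamma^u_h$ onto $\gamma^s_h$. Lift $\gamma_h^u$ by \eqref{eq:TB} to a closed curve in $\{\xi>0\}$, oriented so that $\eta$ increases by $2\pi$. The regularized flow carries it to a lift of $\gamma^s_h$, along which $\eta$ again increases by $2\pi$. The form $\lambda$ is closed on the cylinder swept out, so it has the same integral over the two curves.

The lift of the symmetric orbit passes through a point with $\xi=p_\eta=0$. It is therefore invariant under the reversor $(\xi,\eta,p_\xi,p_\eta)\mapsto(-\xi,\eta,p_\xi,-p_\eta)$, and it ends in $\{\xi<0\}$. So the whole lift of $\gamma_h^s$ lies in $\{\xi<0\}$, where increasing $\eta$ means decreasing $\phi$. With both curves oriented by increasing $\phi$, we obtain
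\[
\oint_{\gamma^u_h}G\,d\phi=-\oint_{\gamma^s_h}G\,d\phi .
\]
The claim follows, since $|G+h|<\frac1{10}$ on both curves.
\end{proof}

\section{Bounds on the stable manifold for small mass ratio}\label{sec:bounds}

Throughout this section $\mu\le10^{-3}$, and we call the primaries the Sun and Jupiter. Let $\mathcal B=\{d\le\frac14\}$. In the \emph{modified problem} we replace the term $\mu/d$ of $U$ by $\mu f(d)$, where $f=1/d$ for $d\ge\frac14$ and $f=6-32d^2$ for $d\le\frac14$. The new force is Lipschitz near Jupiter, with $0\le f\le6$ and $|f'|\le16$. Only the Sun needs to be regularized. With Levi-Civita's regularization the modified flow is continuous in $\mu\in[0,10^{-3}]$.

\subsection{Following the manifold back to the perihelion}

We use non-rotating axes centred at the Sun. Let $x$ be the position of the particle, so that $|x|=\rho$. Let $e$ be the position of Jupiter, a unit vector rotating with unit speed. Put
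\[
g=x\wedge\dot x,\qquad K=\frac{|\dot x|^2}2-\frac m\rho,\qquad A=\Big(|\dot x|^2-\frac m\rho\Big)x-(x\cdot\dot x)\dot x .
\]
These quantities are continuous through collisions with the Sun. We have $\ddot x=-mx/\rho^3+F$, where $F=\mu\nabla_xf(|x-e|)-\mu e$. Direct computation gives
\begin{gather}
K=g+h-\mu\,x\cdot e+\mu f+\tfrac12\mu^2,\qquad \frac{d^2}{dt^2}\frac{\rho^2}2=2K+\frac m\rho+x\cdot F,\label{eq:K}\\
\dot g=\mu\,(x\wedge e)\Big(\frac{|f'|}d-1\Big),\quad A\cdot x=g^2-m\rho,\quad A\wedge x=g\,x\cdot\dot x,\quad |\dot A|\le2\rho|\dot x||F|.\label{eq:A}
\end{gather}
Since $|x\wedge e|\le\min(d,\rho)$, for $\rho\le2.5$ we have $|F|\le17\mu$ and $|\dot g|\le16\mu$. If also $\rho\ge1.5$, then $|F|\le5\mu$ and $|\dot g|\le4\mu$.

\begin{lemma}\label{lem:back}
Follow an orbit of the modified problem backwards from $\gamma^s_h$.
\begin{enumerate}
\item If $|h|>2.1$, it reaches $\dot r=0$ at a point with $2<r<r_0$.
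\item If $|h|\le2.1$, it reaches $r=2.4$, and then a perihelion $x\cdot\dot x=0$, at which $|q|<r_0$. Between these two points $|g+h|\le0.04$.
\item In the second case put $t=0$ at the perihelion. If $\rho(0)<1.3$, then on the time interval around $0$ where $\rho\le1.3$, the function $\rho^2$ is strictly convex and
\[
|g+h|\le0.06,\qquad |t|\le0.741\rho^{3/2}.
\]
\end{enumerate}
The sections $\dot r=0$ and $x\cdot\dot x=0$ are reached transversally, in a time bounded uniformly for $h\in I$.
\end{lemma}

\begin{proof}
For $r\ge2$ the distances $\rho$ and $d$ are at least $r-1$ and differ by at most $1$. Hence
\[
|\dot E|\le\mu r\,|d^{-3}-\rho^{-3}|\le\mu r\big((r-1)^{-3}-r^{-3}\big)\le14\mu r^{-3}.
\]
Also $r(2U+q\cdot\nabla U)\ge0.99$. Thus, as long as $r\ge2$, $\dot r\ge0$ and $|rE|\le0.04$, we may apply \eqref{eq:time} to $r$ with $k=0.9$. Since $rE\to0$ at infinity, this gives $|E|\le0.017r^{-3/2}$. So the bound on $rE$ persists, $|G+h|\le0.0061$, and
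\[
1.97r\le r^2\dot r^2+G^2\le2.03r .
\]
If $|h|>2.1$, this is impossible at $r=2$, and item 1 follows.

If $|h|\le2.1$, the orbit reaches $r=2.4$ with $r\dot r>0.5$. There $g-G$ and $x\cdot\dot x-r\dot r$ are at most $0.0035$ in absolute value. So $|g+h|\le0.0081$ and $x\cdot\dot x>0$.

While $\rho\le2.401$ and $|g+h|\le0.06$, \eqref{eq:K} gives $K\ge-0.06-\mu\rho$. Therefore \eqref{eq:time} applies to $\rho$ with $k=0.65$, and with $k=0.81$ in $\{\rho\le1.3\}$. The perihelion is thus reached within time $3.08$, of which at most $1.52$ is spent in $\{\rho\le1.5\}$. On this arc
\[
|g+h|\le0.0081+4\mu\cdot3.08+12\mu\cdot1.52<0.04 .
\]
Continuing back to $\rho=1.3$ takes time at most $1.1$ and adds at most $0.018$. So the assumption $|g+h|\le0.06$ persists, and item 3 follows.

At the perihelion write $\rho_0=\rho(0)$ and $a=m+2K\rho_0$. Then $A(0)$ has length $a$ and points to the perihelion, and
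\begin{equation}\label{eq:peri}
a\ge0.999-2\rho_0(0.04+\mu\rho_0),\qquad g(0)^2=\rho_0(m+a)\ge1.79\rho_0 .
\end{equation}
Hence $|q|\le(|h|+0.04)^2/1.79+\mu<r_0$.
\end{proof}

Let $\theta(t)$ be the angle from $A(0)$ to $x(t)$, and put $\beta=\arcsin\frac14<0.253$. At a point of $\mathcal B$ we have $\frac34\le\rho\le\frac54$, and the angle between $x$ and $e$ is at most $\beta$.

In the interval of item 3, for $\rho\le\frac54$, we have $K\le0.0675$ and $|\dot A|\le0.057$. So \eqref{eq:A} gives
\begin{equation}\label{eq:conic}
\big|a\cos\theta-(g^2/\rho-m)\big|\le0.057|t|,\qquad |t|\le1.036 .
\end{equation}

\begin{lemma}\label{lem:angle}
In the interval of item 3 suppose that $\frac34\le\rho\le\frac54$, and represent $\theta$ in $[-\pi,\pi]$.
\begin{enumerate}
\item If $1.05\le|h|\le2.1$ and $t\ge0$, then $|\theta|+t<\pi-\beta$.
\item If $|h|\le1.05$ and $t\ge0$, or if $|h|\le1$ and $t$ has either sign, then $|\theta|>|t|+\beta$.
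\end{enumerate}
For $|h|\le1.05$ one has $\rho_0<0.67$ and $a\ge0.94$.
\end{lemma}

\begin{proof}
In case 1, $|g|\ge1.01$, and $a\ge0.895$ by \eqref{eq:peri}. Then \eqref{eq:conic} gives $\cos\theta\ge-0.272$, so $|\theta|<1.847$. This suffices, since $1.847+1.036+0.253<\pi$.

In case 2, $|g|\le1.09$, and \eqref{eq:peri} gives the bounds on $\rho_0$ and $a$. Item 3 of Lemma \ref{lem:back} and \eqref{eq:conic} yield the following table, which proves the claim.
\[
\begin{array}{c|c|c|c}
\rho&|t|\le&\cos\theta\le&\cos(|t|+\beta)\ge\\\hline
{[0.75,\,0.85]}&0.581&0.66&0.67\\
{[0.85,\,1.05]}&0.798&0.48&0.49\\
{[1.05,\,1.25]}&1.036&0.21&0.27
\end{array}
\]
\end{proof}

\subsection{Symmetric homoclinic orbits}

\begin{proposition}\label{pr:sym}
Let $0<\mu\le10^{-3}$. For every $h\in I$ the PCR3BP has a homoclinic point $z_h\in\gamma^u_h$ with the following properties.
\begin{enumerate}
\item Its orbit avoids $\mathcal B$ and has $\min|q|<r_0$, and $\tau(z_h)$ is bounded uniformly in $h$.
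\item The point $z_h$ is either a crossing or degenerate.
\item For $\frac1{10}\le|h|\le1$ the orbit has no collision, and it contains a fixed point of $\mathcal S$ over the open segment between the primaries.
\item The orbit has a collision for at most finitely many $h$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi$ be the section reached in item 1 or item 2 of Lemma \ref{lem:back}. On $\Pi$, let $\varpi$ be the polar angle $\phi$ in the first case, and the angle from $e$ to $A$ in the second. The involution $\mathcal S$ preserves $\Pi$ and changes the sign of $\varpi$. Its fixed points on $\Pi$ are the points with $\varpi\in\{0,\pi\}$.

Following the modified flow backwards, we regard $\varpi$ as a map $\gamma^s_h\to\mathbb T$. It depends continuously on $\mu$, and for $\mu=0$ it is a rotation. So it has degree one.

Put $\varpi_*=0$ if $|h|\le1.05$, and $\varpi_*=\pi$ otherwise. An orbit with $\varpi=\varpi_*$ is symmetric, hence homoclinic. It avoids $\mathcal B$. This is clear if $|h|>2.1$ or $\rho_0>\frac54$. Otherwise, for $t\ge0$ the angle between $x$ and $e$ is at least $|\theta|-t$ when $\varpi_*=0$, and at least $\pi-|\theta|-t$ when $\varpi_*=\pi$. By Lemma \ref{lem:angle} it exceeds $\beta$ whenever $\frac34\le\rho\le\frac54$. The case $t\le0$ follows by symmetry.

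Such an orbit is therefore an orbit of the PCR3BP, and $\varpi$ is analytic near it. The accumulation points of $\{\varpi=\varpi_*\}$ form an open and closed subset of $\gamma^s_h$, which is empty because the degree is one. For the same reason $\varpi-\varpi_*$ changes sign at one of its finitely many zeros. Let $z_h$ be the point of $\gamma^u_h$ on the corresponding orbit. Item 1 follows from Lemma \ref{lem:back}.

Near the symmetric point, choose analytic coordinates $(y_1,y_2)$ on $\Pi$ in which $\mathcal S(y_1,y_2)=(y_1,-y_2)$. The stable manifold cuts $\Pi$ in a regular analytic arc $C$ which passes from one side of $\{y_2=0\}$ to the other. The unstable manifold cuts it in $\mathcal SC$.

If $C$ is a graph $y_2=\psi(y_1)$, then $\psi$ changes sign, and $C$ crosses $\mathcal SC$. Otherwise $C$ is a graph $y_1=\psi(y_2)$. The odd analytic function $\psi(y_2)-\psi(-y_2)$ then either changes sign at an isolated zero or vanishes identically. This proves item 2.

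A collision can occur only at the perihelion, and it requires $g(0)=0$, so $|h|\le0.04$. Together with $\varpi_*=0$ and $\rho_0<0.67$ this proves item 3.

Finally, let $Z\subset[-0.04,0.04]$ be the set of energies for which some orbit of Lemma \ref{lem:back} has $\rho_0=0$ and $\varpi=0$. This set is closed. Each level has exactly one collision state with $\varpi=0$, and it depends analytically on $h$. Near a point of $Z$, the set $Z$ is the zero set of an analytic function, namely the value of $v^+$ where the orbit of this state meets $\Sigma^+$. So the accumulation points of $Z$ form an open and closed proper subset of $I$. Hence $Z$ is finite, which proves item 4.
\end{proof}

\section{Proof of the main Theorem}\label{sec:main}

By Propositions \ref{pr:cross} and \ref{pr:sym}, and since $I$ can be taken arbitrarily large, it suffices to prove two statements. First, $z_h$ is degenerate for only finitely many $h$ in each compact subset of $I$. Second, it is not degenerate when $\frac1{10}\le|h|\le1$.

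\subsection{The exceptional set is discrete}

Suppose that the first statement fails. Let $I_0\subset I$ be the set of energies whose level contains a totally degenerate point. It is open, and by Lemma \ref{lem:limit} it is not empty.

For $h\in I_0$ the point $z_h$ is totally degenerate, by Lemma \ref{lem:spread}. Since $\tau(z_h)$ is bounded, Lemma \ref{lem:limit} shows that $I_0$ is closed in $I$. Hence $I_0=I$, and every point of $\gamma^u_{1/2}$ is degenerate. By item 3 of Proposition \ref{pr:sym}, this contradicts Lemma \ref{lem:parity}.

\subsection{The energies $\frac1{10}\le|h|\le1$}

Suppose that $z_h$ is degenerate. Let $\mathcal J$ be its connected component in the set of degenerate points of $\gamma^u_h$. We show that $\tau$ is bounded on $\mathcal J$. Then $\mathcal J=\gamma^u_h$ by Lemma \ref{lem:limit}, which again contradicts Lemma \ref{lem:parity}.

\medskip\noindent\textbf{The case $h>0$.} The action of the orbit from $z$ to $T(z)$ is
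\[
\int\lambda=\int\big(\tfrac12|p|^2+U+h\big)\,dt\ge h\tau(z).
\]
Its differential along $\mathcal J$ is $T^*(G\,d\phi)-G\,d\phi$. Since $T$ is injective, the action is bounded on $\mathcal J$, and so is $\tau$.

\medskip\noindent\textbf{The case $h<0$.} We first examine the motion relative to Jupiter. The vector $D=x-e$ has length $d$ and satisfies $\ddot D=-\mu D/d^3-m(x/\rho^3-e)$. For $\rho\ge\frac34$,
\[
D\cdot\Big(\frac x{\rho^3}-e\Big)\le\frac{1+\rho^{-3}}2\,d^2\le1.7d^2 .
\]
The speed in the rotating frame satisfies
\[
|\dot q|^2=2h+m(\rho^2+2/\rho)+\mu(d^2+2/d)-\mu m\ge0.99+2\mu/d .
\]
Also $|\dot D|^2\ge(|\dot q|-d)^2\ge\frac12|\dot q|^2-d^2$. Consequently, for $\rho\ge\frac34$,
\begin{equation}\label{eq:d}
\frac{d^2}{dt^2}\frac{d^2}2\ge0.495-2.7d^2,\qquad\text{and}\qquad \ddot d\ge-1.77\,d\quad\text{if }d\ge\tfrac14 .
\end{equation}
In particular $d^2$ is uniformly convex in time near $\mathcal B$, also through collisions.

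\begin{lemma}\label{lem:two}
Let $-1\le h\le-\frac1{10}$. In the interval of item 3 of Lemma \ref{lem:back} there are no times $t_1<t_2$ with $d(t_1)=d(t_2)=\frac14$ and $d\ge\frac14$ on $[t_1,t_2]$.
\end{lemma}

\begin{proof}
Since $\rho_0<\frac34$, neither time is $0$. Suppose first that they have the same sign. Then $\frac34\le\rho\le\frac54$ on $[t_1,t_2]$, and $t_2-t_1\le1.04$. At an interior maximum $t_*$ of $d$, the first inequality in \eqref{eq:d} gives $d(t_*)>0.4$. The second gives $d(t)\ge0.4\cos(1.34(t-t_*))>\frac14$ for $t\in[t_1,t_2]$ with $|t-t_*|\le0.52$. This is false at one of the endpoints.

Now let $t_1<0<t_2$. We have $g\ge0.04$, so the continuous angle $\theta$ with $\theta(0)=0$ is increasing. We claim that
\begin{equation}\label{eq:adv}
\beta<|\theta(t_i)|-|t_i|<\pi-\beta,\qquad i=1,2 .
\end{equation}
The lower bound follows from Lemma \ref{lem:angle}. For the upper bound, the formula for $A\wedge x$ shows that the angle from $A(t)$ to $x(t)$ never reaches $\pm\pi$. The vector $A$ turns by at most $0.061|t|$. So $|\theta|\le\pi+0.061|t|$, which suffices if $|t_i|\ge0.27$.

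If $|t_i|<0.27$, integrating $\dot\rho^2\le2.2/\rho$ gives $\rho_0>0.133$. Then $g(t_i)>0.5$, by \eqref{eq:peri} and the bound on $\dot g$. Now \eqref{eq:conic} gives $\cos\theta(t_i)>-0.87>-\cos\beta$. As $|\theta(t_i)|<\pi+\beta$, we get $|\theta(t_i)|<\pi-\beta$. This proves \eqref{eq:adv}.

The angle from $e$ to $x$ is $\theta-t$ plus a constant. By \eqref{eq:adv}, between $t_1$ and $t_2$ it increases by an amount in $(2\beta,2\pi-2\beta)$. This is impossible, because at both times it is within $\beta$ of a multiple of $2\pi$.
\end{proof}

Call $z\in\mathcal J$ \emph{simple} if its orbit meets $\{\rho\le1.3\}$ in a single time interval, with $\rho<1.3$ in the interior, and meets $\mathcal B$ in at most one time interval. The point $z_h$ is simple.

By Lemma \ref{lem:back} and reversibility, every orbit of $\mathcal J$ is transversal to $\{\rho=1.3\}$ at its first entry and its last exit. Together with the convexity of $d^2$, this shows that the simple points form an open set.

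Apart from its visit to $\mathcal B$, a simple orbit consists of a piece described by Lemma \ref{lem:back} and the mirror image of such a piece. The visit has bounded duration by \eqref{eq:d}. So $\tau$ is bounded on the simple points.

It remains to show that a limit $z\in\mathcal J$ of simple points is simple. Passing to a subsequence, either the approximating orbits miss $\mathcal B$, or their visits converge to a time interval on which $d\le\frac14$. Outside that interval, or everywhere in the first case, the orbit of $z$ has $d\ge\frac14$. It is therefore described there by Lemma \ref{lem:back} or by its mirror image. This gives the condition on $\rho$. A second contact with $\mathcal B$ would give, possibly after applying $\mathcal S$, two times as in Lemma \ref{lem:two}. So $z$ is simple.

All points of $\mathcal J$ are therefore simple, and $\tau$ is bounded on $\mathcal J$. This completes the proof of Theorem \ref{th:main}. \qed

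\section{Energy levels without oscillatory motions}\label{sec:gap}

Let $\mu=\frac12$ and $h=\frac34$. In this section we write
\[
c=\cosh\xi,\quad s=\sinh\xi,\quad C=\cosh2\xi,\quad S=\sinh2\xi,\qquad P=-p_\xi,\quad Q=-p_\eta,\quad \chi=-2\eta .
\]
We have $8\rho d=C-\cos\chi$, $2\rho d\,U=c$ and $8\rho d\,G=P\sin\chi-QS$. The regularized Hamiltonian is
\[
\tfrac12(P^2+Q^2)-\tfrac18(P\sin\chi-QS)-\tfrac12c-\tfrac h8(C-\cos\chi).
\]
With a prime for the derivative in regularized time, and with $u=P-\frac18\sin\chi$, the equations are
\begin{equation}\label{eq:ode}
\xi'=-u,\qquad \chi'=2Q+\tfrac14S,\qquad P'=\tfrac14(QC-2s-hS),\qquad Q'=\tfrac14(P\cos\chi+h\sin\chi).
\end{equation}
The energy relation is
\begin{equation}\label{eq:en}
\Psi(Q):=Q^2+\tfrac14QS=c+\tfrac h4C-P^2+\tfrac14(P\sin\chi-h\cos\chi).
\end{equation}

Along a parabolic orbit coming from $\xi=+\infty$ we have $P^2+Q^2=c+2\rho dE$, $E=O(r^{-3})$ and $G\to-h$. Hence, as $t\to-\infty$,
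\begin{equation}\label{eq:asy}
P>0,\qquad P^2/c\to1,\qquad Q\to h .
\end{equation}

\subsection{Barriers}

\begin{lemma}\label{lem:bar}
On the energy level, for $\xi\ge0$, the following hold.
\begin{enumerate}
\item If $P>0$, $P^2=0.9c-0.88$ and $Q\ge0$, then $(P^2-0.9c)'>0$.
\item If $P>0$, $P^2=1.1c-0.24$ and $c\ge2$, then $(P^2-1.1c)'<0$.
\item If $P^2\le1.1c-0.24$ and $c\ge2$, then $\Psi(Q)>0.955$.
\item If $c\le2$, $0\le Q\le\xi/3$ and $u>0$, then $u\ge1$ and $(Q-\xi/3)'>0$.
\item If $Q\le0$, then $u'\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon=\pm1$, $\alpha=1-\varepsilon/10$ and $P^2=\alpha c-b$. By \eqref{eq:ode},
\[
(P^2-\alpha c)'=\tfrac12PC\,(Q-Q_*),\qquad Q_*=Q_0+Q_1\sin\chi,\quad Q_0=\frac{3S/4+\varepsilon s/5}{C},\quad Q_1=\frac{\alpha s}{4PC}.
\]
By \eqref{eq:en},
\begin{equation}\label{eq:diff}
\Psi(Q)-\Psi(Q_*)=\Delta+\Lambda\sin\chi-\tfrac3{16}\cos\chi-Q_1^2\sin^2\chi ,
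\end{equation}
where $\Lambda=\frac14P-Q_1(2Q_0+\frac14S)$ and $\Delta=c+\frac3{16}C-P^2-\Psi(Q_0)$. Using $C=2c^2-1=1+2s^2$ and $S=2sc$, we find
\[
\Delta=\frac{\varepsilon c}{20}+b-\frac9{16}-\frac{\varepsilon c/4-0.1675}{C}+\frac{0.5825+0.3\varepsilon c}{C^2}.
\]
The function $\Psi$ increases on $[-S/8,\infty)$.

\emph{Item 1.} Here $\varepsilon=1$ and $b=0.88$. Since $Q\ge0$, it suffices to show that \eqref{eq:diff} is positive. This follows from
\begin{equation}\label{eq:goal}
\Delta-Q_1^2>\sqrt{\Lambda^2+9/256}.
\end{equation}
From $P^2\ge0.9(c-1)$ and $c(c+1)\le2C$ we get $Q_1^2\le0.9(c+1)/(16C^2)$ and $Q_1S\le P$. Also $0\le Q_0\le0.85$. Therefore
\[
\Lambda^2\le\max\Big(\frac{P^2}{16},\,4Q_0^2Q_1^2\Big)\le\max\Big(\frac{P^2}{16},\,\frac{0.163(c+1)}{C^2}\Big).
\]
The ratio $(c/4-0.1675)/C$ is at most $0.0825$ for $c\ge1$, and at most $0.0475$ for $c\ge2$.

For $c\ge2$ we obtain $\Delta-Q_1^2\ge c/20+0.27$ and $\Lambda^2\le P^2/16$. Then \eqref{eq:goal} follows from
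\[
(0.2c+1.08)^2-(0.9c-0.3175)=0.04c^2-0.468c+1.4839>0,
\]
which holds because the discriminant is negative.

For $1\le c\le2$ put $y=C^{-2}$. We obtain $\Delta-Q_1^2\ge c/20+0.235+0.76y$ and $\Lambda^2\le\max(P^2/16,\,0.49y)$. Then \eqref{eq:goal} follows from the two inequalities
\[
(0.2c+0.94)^2>0.9c-0.3175,\qquad (0.285+0.76y)^2>\tfrac9{256}+0.49y .
\]
The first holds for $c\le2$ and the second for all $y$.

\emph{Item 2.} Here $\varepsilon=-1$, $b=0.24$ and $c\ge2$. Since $Q_*\ge-S/8$, it suffices to show that \eqref{eq:diff} is negative. The formula for $\Delta$ gives $-\Delta\ge c/20+0.227$. Moreover
\[
P^2-4P\Lambda=0.55\Big(1-\frac1C\Big)\Big(\frac{3c-0.4}C+\frac c2\Big)\in[0.275c,\ 0.52c].
\]
Hence $0\le4P\Lambda\le0.825c-0.24\le\frac34P^2$, and $16\Lambda^2\le0.62c-0.18$. The inequality $\Delta^2>\Lambda^2+9/256$ now follows from
\[
(0.2c+0.908)^2-(0.62c+0.3825)\ge0.04c^2-0.2568c+0.4419>0 ,
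\]
where the discriminant is again negative.

\emph{Item 3.} By \eqref{eq:en},
\[
\Psi(Q)\ge\tfrac38c^2-0.1c+0.0525-\tfrac14\sqrt{1.1c+0.3225}.
\]
The right side increases for $c\ge2$, and it exceeds $0.955$ at $c=2$.

\emph{Item 4.} Using \eqref{eq:en}, $\xi\le s$ and $c\ge1+\xi^2/2$,
\[
u^2=c+\tfrac3{16}(C-\cos\chi)+\tfrac1{64}\sin^2\chi-\Psi(Q)\ge c+\tfrac38s^2-\tfrac19\xi^2-\tfrac13s^2\ge1 .
\]
So $4Q'=u\cos\chi+\frac34\sin\chi+\frac18\sin\chi\cos\chi\ge-\frac{21}{16}u$. This gives $(Q-\xi/3)'\ge(\frac13-\frac{21}{64})u>0$.

\emph{Item 5.} By \eqref{eq:ode}, $u'=\frac14Q(C-\cos\chi)-\frac12s-S(\frac3{16}+\frac1{32}\cos\chi)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:gap}}

In $\{\xi\ge0\}$ consider the set
\[
\mathcal T=\{c\ge2,\ Q>0,\ P^2\le1.1c-0.24\}\ \cup\ \{c\le2,\ Q\ge\xi/3\}.
\]
An orbit cannot leave $\mathcal T$ in forward time while $\xi\ge0$ and $u>0$. Indeed, items 2 and 3 of Lemma \ref{lem:bar} keep it in the first piece until $c=2$. There $\Psi(Q)=Q^2+\sqrt3\,Q>0.955$ gives
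\[
Q>0.439>\tfrac13\log(2+\sqrt3)=\xi/3 ,
\]
and item 4 preserves the strict inequality $Q>\xi/3$.

\emph{The incoming half.} By \eqref{eq:asy}, an orbit of $P^-$, lifted so that it comes from $\xi=+\infty$, starts in $\mathcal T$ with $P>\sqrt{0.9c-0.88}$. This inequality implies $u>\sqrt{0.02}-\frac18>0$, so the orbit stays in $\mathcal T$ as long as it holds. In $\mathcal T$ we have $Q\ge0$, so by item 1 the inequality persists. Hence the orbit reaches $\xi=0$, at a point with $u>0$ and $Q>0$.

\emph{The outgoing half.} The map $(\xi,\chi,P,Q)\mapsto(-\xi,\chi,P,-Q)$ reverses the flow of \eqref{eq:ode}. So the future of our orbit is the mirror image of the past of a point with $\xi=0$, $u=u_0>0$ and $Q<0$. This point is not in $\mathcal T$, and its past stays outside $\mathcal T$ as long as $u>0$.

Outside $\mathcal T$, a point with $u>0$ has either $Q\le0$ or $u\ge1$. This follows from item 4 if $c\le2$, and from $P^2>1.96$ if $c\ge2$. By item 5, we conclude that $u\ge\min(u_0,1)$ throughout the past. Hence $\xi\to+\infty$ in backward time. The motion is not parabolic, since otherwise \eqref{eq:asy} would put the orbit in $\mathcal T$. So it is hyperbolic.

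We have proved that every regularized orbit through $\gamma^u_h$ eventually satisfies \eqref{eq:hyp}. This condition is open, and $\gamma^u_h$ is compact and depends continuously on $(\mu,h)$. Therefore, for all parameters near $(\frac12,\frac34)$, every orbit through a neighbourhood of $\gamma^u_h$ in $\Sigma^-$ escapes hyperbolically or has a collision. This proves the claim about $P^-$.

Suppose that such a level contains an orbit of $OS^+$. Then $r$ has a sequence of local maxima, at times tending to $+\infty$, with values tending to $\infty$. At these points $\ddot r\le0$ gives $G^2\le2r$, so $E=O(1/r)$. By \eqref{eq:concave} they are the maxima of excursions from $\Sigma^+$ to $\Sigma^-$. By Lemma \ref{lem:exc}, the return points approach $\gamma^u_h$. So the orbit is hyperbolic or has a collision, a contradiction. The statements about $P^+$ and $OS^-$ follow by reversibility. \qed

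\end{document}
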